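\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\rmax}{rmax}
\newcommand{\ddc}{dd^c}
\newcommand{\om}{\omega}
\newcommand{\homg}{\widehat{\omega}}
\newcommand{\vep}{\varepsilon}
\newcommand{\db}{\bar\partial}
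\newcommand{\BC}{\mathbb C}
\newcommand{\BR}{\mathbb R}
\newcommand{\BD}{\mathbb D}
\newcommand{\CC}{\mathcal C}
\newcommand{\CF}{\mathcal F}
\newcommand{\CI}{\mathcal I}
\newcommand{\CN}{\mathcal N}
\newcommand{\CX}{\mathcal X}
\newcommand{\reg}{\mathrm{reg}}

\title{Ricci curvature of cscK metrics on smoothable varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the cscK metrics on the smooth fibres of a K\"ahler $\mathbb Q$-Gorenstein smoothing of a klt variety have uniformly bounded Ricci curvature when the Mabuchi functional of the central fibre is coercive. The limiting singular cscK metric therefore has bounded Ricci curvature, and its completion is a non-collapsed RCD space. The proof rests on a pointwise Schauder estimate for the complex Hessian that does not involve the full curvature tensor, and on a {\L}ojasiewicz inequality near Calabi--Yau cones whose links may be singular.
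\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The existence problem for constant scalar curvature K\"ahler (cscK) metrics on a fixed manifold is by now well understood. Chen and Cheng \cite{ChCh21} showed that coercivity of the Mabuchi functional produces such a metric, and uniform versions of the Yau--Tian--Donaldson correspondence were obtained in \cite{BJ25, DZ25, Tru26}. Moduli theory asks for more: one has to know what happens to the metrics when the manifold degenerates.

For K\"ahler--Einstein metrics there is a precise answer in the non-collapsed case. The limits are described by Cheeger--Colding theory \cite{CC, CCT02}, and Donaldson and Sun \cite{DS14, DS17} identified them with normal varieties. See \cite{Sze24, GSS26} for the RCD property of singular K\"ahler spaces. The starting point of this theory is a bound on the Ricci curvature.

The cscK equation prescribes only the trace of the Ricci tensor. In his study of algebraic families of cscK metrics, Donaldson \cite{Don15} took a uniform Ricci bound as a hypothesis. Zhang and Zhou \cite{ZZ26} remark that this bound is not expected in general, and they work around it for non-collapsed surfaces. On the pluripotential side, Pan, T\^o and Trusiani \cite{PTT23} constructed singular cscK metrics on smoothable klt varieties as limits of smooth ones. Existence was later extended in \cite{PT24, Liu26}. The estimates of \cite{PTT23} control the curvature only on compact subsets of the regular locus.

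\smallskip
This article shows that the Ricci bound holds along klt degenerations, in every dimension. There are two contributions:
\begin{itemize}
\item {\bf A priori bound on the Ricci curvature:} we bound the Ricci curvature of the cscK metrics of \cite{PTT23} uniformly in the family and up to the singular set.
\item {\bf Schauder estimate for the complex Hessian:} we bound $\ddc w$ pointwise in terms of $w$ and $\Delta w$, with a constant that does not depend on the full curvature tensor.
\end{itemize}

\subsection*{Bounded Ricci curvature along klt degenerations}
Let $X_0$ be a normal compact K\"ahler variety of dimension $n\geq 2$ with klt singularities. A \emph{K\"ahler $\mathbb Q$-Gorenstein smoothing} of $X_0$ is a proper surjective holomorphic map $\pi:\CX\to\BD$ from a $\mathbb Q$-Gorenstein variety with a K\"ahler form $\om$, whose central fibre is $X_0$ and whose other fibres $X_t$ are smooth and connected. Put $\om_t=\om_{|X_t}$. Polarized smoothings are the main examples.

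Suppose that the Mabuchi functional $\mathbf M_{\om_0}$ is coercive. By \cite[Thm.~C]{PTT23}, after shrinking $\BD$ each class $[\om_t]$ with $t\neq0$ contains a cscK metric $\homg_t$. Along a sequence $t_k\to0$ these metrics converge smoothly on $X_0^\reg$ to a singular cscK metric $\homg_0$.

\begin{bigthm}\label{thmA}
Let $\pi:(\CX,\om)\to\BD$ be a K\"ahler $\mathbb Q$-Gorenstein smoothing of a klt variety $X_0$, and assume that $\mathbf M_{\om_0}$ is coercive. There is a constant $C$ such that for all small $t\neq0$,
\[
-C\,\homg_t\leq\Ric(\homg_t)\leq C\,\homg_t,\qquad \homg_t\geq C^{-1}\om_t,\qquad \diam(X_t,\homg_t)\leq C .
\]
\end{bigthm}

The singularities need not be isolated, and nothing is assumed about their tangent cones. Theorem \ref{thmA} makes the convergence theory of manifolds with bounded Ricci curvature available, with the following consequence.

\begin{bigthm}\label{thmB}
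In this situation, the singular cscK metric satisfies $-C\homg_0\leq\Ric(\homg_0)\leq C\homg_0$ on $X_0^\reg$. The metric completion of $(X_0^\reg,\homg_0)$ is a non-collapsed $\mathrm{RCD}(-C,2n)$ space. It is homeomorphic to $X_0$, and it is the Gromov--Hausdorff limit of $(X_{t_k},\homg_{t_k})$.
\end{bigthm}

\subsection*{A Schauder estimate for the complex Hessian}
Locally, the Ricci form of a cscK metric is $-\ddc H$ for a function $H$ with constant Laplacian. Theorem \ref{thmA} thus comes down to a linear estimate. The usual maximum principle for $\ddc H$ involves the bisectional curvature, which is not controlled along a degeneration.

Fix integers $n\geq2$, $m\geq1$ and a number $v_0>0$. We call a pointed $n$-dimensional K\"ahler manifold $(M,\om,x)$ \emph{admissible} if:
\begin{enumerate}
\item $|\Ric(\om)|\leq1$, $B(x,2)$ is relatively compact, and $\Vol B(x,1)\geq v_0$;
\item $M$ is compact or Stein, and $\om$ is the curvature of a hermitian holomorphic line bundle;
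\item $mK_M$ has a nowhere vanishing holomorphic section $\Omega$ on $B(x,2)$ whose Ricci potential $H=-\frac1m\log|\Omega|^2_\om$ satisfies $|\partial H|\leq1$.
\end{enumerate}

\begin{bigthm}\label{thmC}
For $\delta\in(0,1)$ there is $C=C(n,m,v_0,\delta)$ such that, for every admissible $(M,\om,x)$ and every smooth function $w$ on $B=B(x,1)$,
\[
|\ddc w|(x)\leq C\big(\|w\|_{L^\infty(B)}+\|\Delta w\|_{C^\delta(B)}\big).
\]
\end{bigthm}

As far as we know, this is new even for harmonic functions on Calabi--Yau manifolds. The closest earlier results are Liouville theorems. On a Calabi--Yau cone, harmonic functions of degree less than two are pluriharmonic. Those of degree two are, modulo pluriharmonic functions, Hamiltonians of holomorphic Killing fields. See Conlon--Hein \cite{CH13}, Hein--Sun \cite{HS17} and Chiu \cite{Chi24}.

The functions of degree exactly two make Theorem \ref{thmC} a borderline statement. The manifold may be almost conical over arbitrarily many scales $e^{-s}$. Over each of them the quadratic part of $w$ may grow by a factor $1+C\vep(s)$, where $\vep(s)$ measures the deviation from a cone. Monotonicity formulas bound $\sum\vep(s)^2$, which does not control the product of these factors. We close this gap in two steps.

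First, we prove a {\L}ojasiewicz inequality for the volume density (Theorem \ref{thm:loj}). Colding and Minicozzi \cite{CM14} obtained an inequality of this kind near cones with smooth link. Here the link may be singular, and the proof uses complex geometry: integrality of certain Monge--Amp\`ere masses for one side, and Berndtsson's convexity theorem \cite{Ber06} for the other. It gives $\vep(s)\lesssim1/s$ on average, which just fails to be summable.

Second, a sharp $\db$-estimate shows that, to leading order, the growth of $w$ is driven only by the $(1,1)$-part of the deviation from a cone. We show that this part is smaller than $\vep$ by a power, and hence summable.

\subsection*{Organization of the article}
\begin{itemize}
\item Section \ref{sec1} recalls the structure of limit cones and introduces necks.
\item Section \ref{sec2} constructs holomorphic functions and K\"ahler potentials along a neck.
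\item Section \ref{sec3} proves the {\L}ojasiewicz inequality.
\item Section \ref{sec4} proves Theorem \ref{thmC}.
\item Section \ref{sec5} treats cscK metrics and proves Theorems \ref{thmA} and \ref{thmB}.
\end{itemize}

\section{Preliminaries}\label{sec1}

\subsection{Conventions}
We write $\ddc=\frac{i}{2\pi}\partial\db$, $\om=\frac{i}{2\pi}g_{k\bar l}\,dz^k\wedge d\bar z^l$ and $\Delta=g^{k\bar l}\partial_k\partial_{\bar l}$. Lengths are measured with $g_{k\bar l}$, and functions are integrated against $\om^n$. Thus the unit ball of $(\BC^n,\ddc|z|^2)$ has volume one. In tensor formulas the subscripts $k,l$ denote covariant derivatives in a unitary frame, and $\nabla\nabla f=(f_{kl})$.

We freely use the standard analysis on non-collapsed balls with bounded Ricci curvature \cite{LY86, CC}. This means the bounds for heat kernels and Green functions, the mean value inequality, the Cheng--Yau gradient estimate, and the interior $W^{2,2}$ estimate from Bochner's formula. It also includes Rellich's lemma and the convergence of harmonic functions under Gromov--Hausdorff convergence. For pluripotential theory we refer to \cite{BT82, Dem}.

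\subsection{Limit cones}

\begin{thm}[Donaldson--Sun]\label{thm:DS}
Let $(M_j,\om_j,x_j)$ be admissible and let $k_j\to\infty$. Suppose that $(M_j,k_j\om_j,x_j)$ converges to a metric cone $\CC$ pointed at its vertex, with radius function $r$ and density $\Theta=\Vol\{r<1\}$.
\begin{enumerate}
\item $\CC$ is a normal affine variety, and $\ddc r^2$ is a Ricci-flat metric on its regular part. Its coordinate ring is $R=\bigoplus_aR_a$, where $R_a$ consists of the holomorphic functions homogeneous of degree $a$. The degrees that occur are algebraic numbers.
\item Every element of $R$ is a locally uniform limit of holomorphic functions on balls in $M_j$. The metrics $k_j\om_j$ have uniformly bounded potentials on balls of a fixed radius about $x_j$.
\item Embed $\CC$ in $\BC^N$ by homogeneous generators $z_i$ of degrees $a_i>0$. Let $b\in\BR_{>0}^N$ be such that $\sum b_iz_i\partial_{z_i}$ is tangent to $\CC$ and acts on the parallel $m$-canonical form with weight $mn$. Then $\vol(b)\geq\vol(a)=\Theta$.
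\end{enumerate}
\end{thm}

Here $\vol(b)$ is the volume function of Martelli--Sparks--Yau \cite{MSY08}. It equals the Lelong number of $\CC$ at the vertex for the weight $\max_i b_i^{-1}\log|z_i|^2$.

These statements are proved in \cite[\S2 and Appendix]{DS17}, which is written for compact Einstein manifolds. The proofs use the Einstein equation only through the two-sided Ricci bound. They use compactness only for H\"ormander's estimate, which holds on Stein manifolds as well. For versions without the Einstein equation, see \cite[Thm.~1, Cor.~2]{LS21} and \cite{LS22}.

\subsection{Necks}

\begin{defn}
A \emph{neck} is a sequence $(M_j,\om_j,x_j)$, obtained by rescaling admissible manifolds by factors $k_j\to\infty$, together with numbers $T_j\to\infty$ and $\Theta>0$. We require that $r_j^{-2n}\Vol B(x_j,r_j)\to\Theta$ whenever $-\log r_j$ stays at bounded distance from $[0,T_j]$.
\end{defn}

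For any $s_j\in[0,T_j]$, a subsequence of $(M_j,e^{2s_j}\om_j,x_j)$ converges to a metric cone of density $\Theta$ \cite{CC}. We call it a \emph{cone of the neck}. We may assume that the sequence converges for $s_j=0$.

From now until \S\ref{sec:proofC} we fix a neck and drop the index $j$. All assertions are made for large $j$. The constants $C,c>0$ may depend on the neck, but not on $j$ or on the scale $s$.

\section{Analysis on necks}\label{sec2}

\subsection{The Green function}
Choose $\varrho=\varrho_j\to\infty$ with $\varrho_j^2/k_j\to0$. Then $|\Ric|\leq\varrho^{-2}$ and $|\partial H|\leq\varrho^{-1}$. Let $G$ be the Dirichlet Green function of $B(x,\varrho)$, normalized by $G(y,z)\sim d(y,z)^{2-2n}$ near the diagonal. Set
\[
\beta=G(x,\cdot)^{\frac1{1-n}},\qquad q=\frac{|\partial\beta|^2}{\beta},\qquad E=\ddc\beta-q\,\om,\qquad S=\nabla\nabla\beta .
\]
On $B(x,\varrho/2)$ the function $\beta$ is comparable to $d(x,\cdot)^2$, and $q\leq C$. For fixed $j$ we have $|\nabla^i\beta|=O(d^{2-i})$ near $x$, which justifies the integrations by parts with smooth weights below.

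Write $B_s=\{\beta<e^{-2s}\}$, and let $\|\cdot\|_s$ be the $L^2$ norm on $B_s$ for the normalized volume. Since $G$ is harmonic, $\Delta\beta=nq$. For $v$ harmonic and $\chi$ compactly supported, Green's formula gives
\begin{equation}\label{eq:mean}
\int v\,\chi(\beta)\,q=v(x)\int_0^\infty\chi(t)\,d(t^n).
\end{equation}
Bochner's formula for $|\partial\beta|^2=q\beta$ gives Colding's identity \cite{Col12}:
\begin{equation}\label{eq:colding}
\Delta(q\beta^{1-n})=\beta^{-n}\big(|E|^2+|S|^2+\Ric(\partial\beta,\db\beta)\big)\quad\text{away from }x .
\end{equation}
We introduce the non-decreasing function
\[
\lambda(s)=1-\frac1{n(n-1)}\int_{B_s}\beta^{-n}(|E|^2+|S|^2),
\]
and we set
\[
\Theta(s)=\lambda(s)^{n-1},\qquad \vep(s)^2=e^{-\gamma s}+\int_0^\infty e^{-\gamma|s-t|}\,d\lambda(t),\qquad\theta=\frac1n .
\]
The constant $\gamma\in(0,\frac12]$ will be fixed in Theorem \ref{thm:loj}. Note that $\vep(t)^2\leq e^{\gamma|s-t|}\vep(s)^2$.

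\begin{lem}\label{lem:green}
For $s\geq0$ we have $\vep(s)\leq C$ and
\[
\|E\|_s+\|S\|_s\leq C\vep(s),\qquad\|q-\lambda(s)\|_s\leq C\vep(s)^{1+\theta}.
\]
Moreover $\Theta(s)\to\Theta$ uniformly on $[0,T]$, and $\vep(s_j)\to0$ whenever $s_j\leq T_j$ and $s_j\to\infty$.
\end{lem}

\begin{proof}
Let $\sigma$ be the right side of \eqref{eq:colding}. Since $q\to1$ at $x$, we have $\Delta(q\beta^{1-n})=\sigma-n(n-1)\delta_x$ as distributions. The Ricci term of $\sigma$ has mass $O(e^{-2s}\varrho^{-2})$ on $B_s$. Testing against a cut-off function of $\beta$ shows that $\sigma$ has bounded mass on $\{\beta<c\varrho^2\}$. Hence $\vep\leq C$. The bound on $E$ and $S$ follows from the definition of $\lambda$. Green's representation gives
\[
q(y)=1-\frac1{n(n-1)}\int_{\beta(z)<c\varrho^2}\frac{G(y,z)}{G(y,x)}\,\sigma(z)+O\big(\beta(y)\varrho^{-2}\big).
\]
Let $y\in B_s\setminus B_{s+1}$ and $\beta(z)=e^{-2t}$. The kernel is $1+O(e^{s-t})$ for $t\geq s+C$, and $O(e^{t-s})$ for $t\leq s-C$. In the remaining range its $L^{1+\theta}$ mean in $y$ is bounded, because $(1+\theta)(n-1)<n$. The $L^{1+\theta}$ mean of $q-\lambda(s)$ on the annulus is therefore at most
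\begin{equation}\label{eq:qmean}
C\int e^{-|s-t|}\,d\lambda(t)+Ce^{-s}\varrho^{-1}\leq C\vep(s)^2 .
\end{equation}
As $q$ is bounded, the $L^2$ mean is at most $C\vep(s)^{1+\theta}$. Summing over the annuli inside $B_s$ gives the stated estimate.

On a cone of the neck, the rescaled $G(x,\cdot)$ converges to a harmonic function comparable to $r^{2-2n}$, hence to a multiple of it. So $\beta\to\bar\lambda r^2$ and $q\to\bar\lambda$ in $L^1_{\rm loc}$ for some constant $\bar\lambda$. By \eqref{eq:mean}, $\bar\lambda^{n-1}=\Theta$. Testing \eqref{eq:colding} against a function of $\beta$ supported in an annulus now gives $\lambda(s+1)-\lambda(s)\to0$ at bounded distance from $[0,T]$. Thus the left side of \eqref{eq:qmean} tends to zero uniformly on $[0,T]$, and the last two assertions follow.
\end{proof}

To work \emph{at scale $s$} means to replace $\om$ by $\lambda(s)e^{2s}\om$ and $\beta$ by $e^{2s}\beta$. We then abbreviate $\vep=\vep(s)$. At scale $s$ we have $\beta\to r^2$, and \eqref{eq:mean} acquires the factor $\Theta(s)$ on the right. On fixed balls, $\|q-1\|_{L^2}\leq C\vep^{1+\theta}$ and $|\Ric|+|\partial H|\leq\vep^2$.

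\subsection{Holomorphic functions}
The next two lemmas adapt \cite[\S3]{DS17} to necks.

\begin{lem}\label{lem:spectrum}
The numbers $\dim R_a$ are the same for all cones of the neck.
\end{lem}

\begin{proof}
Let $\sigma_i(s)$ be the $i$-th singular value of the restriction of holomorphic $L^2$ functions from $B_s$ to $B_{s+1}$. By normal families and Theorem \ref{thm:DS}(ii), $-\log\sigma_i(s_j)$ converges to the $i$-th degree of the limit cone. In particular $\sigma_i(s+1)-\sigma_i(s)\to0$ uniformly. If the $i$-th degree of some cone differed from that at $s=0$, every intermediate value would also occur. This is impossible, since degrees are algebraic.
\end{proof}

Let $\Sigma$ be this common set of degrees. For $d>0$, let $d^-<d<d^+$ be the neighbouring elements of $\Sigma$. Choose holomorphic functions that converge at scale $0$ to a homogeneous basis of $R$, including the constant $1$. Let $V_d$ be the span of those of degree at most $d$. For a function $f\neq0$ put
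\[
\nu(f,s)=\log\big(\|f\|_s/\|f\|_{s+1}\big).
\]
We write $\dist_s$ for the distance in the norm $\|\cdot\|_s$.

\begin{lem}\label{lem:hol}
Fix $d\in\Sigma$, a positive number $d'\notin\Sigma$ and a small $\kappa>0$. The following hold for $s\in[0,T]$.
\begin{enumerate}
\item If $f$ is holomorphic on $B_s$ and $\nu(f,s)\leq d'$, then $\nu(f,s+1)\leq d'$.
\item Suppose that a space $V$ of holomorphic functions converges to $R_{\leq d}$ at scale $s_0$. Then $\nu(f,s)\leq d+\kappa$ for $f\in V\setminus0$ and $s\geq s_0$, and $V$ converges to $R_{\leq d}$ along all scales in $[s_0,T]$.
\item For $f\in W^{1,2}(B_s)$, and for real $u\in W^{2,2}(B_s)$,
\begin{align*}
\dist_{s+1}(f,V_d)&\leq e^{-d^++\kappa}\dist_s(f,V_d)+Ce^{-s}\|\db f\|_s,\\
\dist_{s+1}(u,\re V_d)&\leq e^{-d^++\kappa}\dist_s(u,\re V_d)+Ce^{-2s}\|\ddc u\|_s .
\end{align*}
\end{enumerate}
\end{lem}

\begin{proof}
(i) Counterexamples with $\|f\|_{s+1}=1$ converge to a holomorphic function on a cone. Its norms on the three balls are at most $e^{d'}$, equal to $1$, and at most $e^{-d'}$. By logarithmic convexity it is homogeneous of degree $d'$, a contradiction.

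(ii) The bound holds on $[s_0,s_0+1]$ by convergence, and it propagates by (i). Orthonormal bases at scale $s$ thus converge to orthonormal functions of growth at most $d+\kappa$. These span $R_{\leq d}$ by Lemma \ref{lem:spectrum}.

(iii) Take counterexamples with $C\to\infty$, normalized so that the distance at scale $s$ is $1$ and is attained at $0$. The last terms then tend to zero. So the functions converge in $L^2_{\rm loc}$ on the unit ball of a cone, and the limit has norm at most $1$.

In the first case the limit is holomorphic. In the second it is harmonic, and pluriharmonic on the regular part. Each homogeneous component $u_a$ with $a>0$ is then the real part of the holomorphic function $\frac2a\nabla^{1,0}r^2(u_a)$. In both cases the part of degree at most $d$ is approximated by elements of $V_d$ or $\re V_d$. The remainder has norm at most $e^{-d^+}$ on the smaller ball, a contradiction.
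\end{proof}

\subsection{K\"ahler potentials}
After shifting $s$ by a constant, Theorem \ref{thm:DS}(ii) provides a uniformly bounded potential $\phi^0$ of $\om$ on $B_0$. Fix $d_0\in\Sigma$ with $d_0\geq4$, and set
\[
[u]_s=e^{2s}\dist_s(u,\re V_{d_0}),\qquad\eta_s=\beta-\lambda(s)\phi^0,\qquad
\alpha(s)=\vep(s)^{1+\theta}+\sum_{t\in\mathbb Z\cap[0,s]}2^{t-s}\|E\|_t .
\]
By Lemma \ref{lem:green}, $\alpha\leq C\vep$. We shall eventually prove that $\alpha$ is summable.

\begin{lem}\label{lem:pot}
We have $[\eta_s]_s\leq C\alpha(s)$ on $[0,T]$. Given $A>1$, for $s$ large the metric at scale $s$ has a potential $\phi$ on $\{\beta<A\}$ such that
\[
\|\phi-\beta\|_{W^{2,2}}\leq C\alpha(s),\qquad|\partial\phi|\leq C .
\]
It converges uniformly to $r^2$ when $s,j\to\infty$.
\end{lem}

\begin{proof}
We have $\ddc\eta_s=E+(q-\lambda(s))\om$. Lemma \ref{lem:hol}(iii) gives
\[
[\eta_s]_{s+1}\leq\tfrac14[\eta_s]_s+C\|E\|_s+C\vep(s)^{1+\theta}.
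\]
Moreover
\begin{equation}\label{eq:etashift}
\eta_{s+1}=\eta_s+\Big(\frac{\lambda(s+1)}{\lambda(s)}-1\Big)(\eta_s-\beta),
\end{equation}
and the coefficient in parentheses is both $o(1)$ and $O(\vep(s)^2)$. So $[\eta_{s+1}]_{s+1}$ obeys the same inequality with $\frac12$ in place of $\frac14$. Iterating from $[\eta_0]_0\leq C$ proves the first claim.

Now take $\phi=e^{2s}(\lambda(s)\phi^0+\re h)$, where $h\in V_{d_0}$ is optimal for $\eta_s$ on a ball larger by a fixed factor. At scale $s$ we have $\Delta\phi=n$ and $\Delta(\beta-\phi)=n(q-1)$. The interior estimates give the remaining claims.
\end{proof}

At scale $s$ we always use this potential, on a ball as large as needed, and we write
\[
\xi=\nabla^{1,0}\phi,\qquad\psi=|\xi|^2-\phi,\qquad\rho=(1-\phi)_+ .
\]
Thus $\xi f=\phi_{\bar k}f_k$ and $\dv\xi=n$. Since $|\partial\beta|^2=q\beta$, Lemma \ref{lem:pot} and \eqref{eq:mean} give
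\begin{equation}\label{eq:psi}
\|\psi\|_{L^2}+\|\nabla\nabla\phi\|_{L^2}\leq C\vep,\qquad\int\chi(\phi)=\Theta(s)\int_0^\infty\chi\,d(t^n)+O(\vep)
\end{equation}
for Lipschitz functions $\chi$ that vanish for large arguments.

\section{A {\L}ojasiewicz inequality}\label{sec3}

This section is devoted to the following result.

\begin{thm}\label{thm:loj}
There are $\gamma,C,l_0>0$ such that for $l_0\leq s\leq T-l_0$,
\[
-C\vep(s)\leq\Theta(s)-\Theta\leq C\vep(s)+\frac C{T-s}.
\]
\end{thm}

The function $\vep$ increases when $\gamma$ decreases. Arguing by contradiction, it therefore suffices to take scales $s=s_j$ with $s\to\infty$ and $T-s\to\infty$, and to prove the inequalities along a subsequence for some $\gamma$ and $C$. We fix such scales, with limit cone $\CC$. We also fix $d\in\Sigma$ such that $R_{\leq d}$ generates its coordinate ring.

\subsection{Integrality of Monge--Amp\`ere masses}

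\begin{lem}\label{lem:trop}
Let $z=(z_1,\dots,z_N)$ be holomorphic functions that converge at scale $s$ to homogeneous generators of $R$, of degrees $a_i>0$. For $b$ near $a$ there are psh functions $u_b$ on $\BC^N$, smooth in $(b,z)$ for $z\neq0$, with
\[
u_b(e^{tb_1}z_1,\dots,e^{tb_N}z_N)=u_b(z)+2\re t .
\]
There is also a smooth function $\CF(b)$, independent of $j$, such that the following hold along a subsequence.
\begin{enumerate}
\item A compact sublevel set $K_b$ of $u_b\circ z$ contains $\{\phi\leq1\}$, and every bounded psh function on $K_b$ that equals $u_b\circ z$ near $\partial K_b$ has Monge--Amp\`ere mass exactly $\CF(b)$.
\item If $\sum b_iz_i\partial_{z_i}$ is tangent to $\CC$, then $\CF(b)=\vol(b)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\ell_i=\log|z_i|^2+c_i$. Any $n+1$ coordinates satisfy a polynomial relation on $\CC$. Take for $(c_i)$ a large multiple of a vector with rationally independent entries. Then one monomial of each relation dominates the others on the corresponding torus. Hence no $n+1$ of the $\ell_i$ vanish at the same point of $\CC$. This persists when a multiple of $a$ is added to $(c_i)$, so we may assume that all $\ell_i<0$ on $\{r\leq2\}$.

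By compactness there is $\sigma>0$ with the following property, for $b$ near $a$ and $j$ large. At a point where all $\ell_i/b_i\leq10\sigma$, at most $n$ of these numbers exceed $-10\sigma$.

Let $\rmax$ be the regularized maximum of \cite[I.5.18]{Dem} with parameter $\sigma$. It lies between $\max$ and $\max+\sigma$, and it ignores any argument that is $2\sigma$ below another. Set
\[
u_b=\rmax(\ell_1/b_1,\dots,\ell_N/b_N),\qquad U_b=\rmax(0,\ell_1/b_1,\dots,\ell_N/b_N),\qquad K_b=\{u_b\leq4\sigma\}.
\]
Then $U_b$ is smooth and equals $u_b$ near $\partial K_b$. Near any point of $K_b$ we have $U_b=\rmax(0,\ell_i/b_i)_{i\in I}$ for some set $I$ of $n$ indices. As a function on $\BC^n$, the right side has Monge--Amp\`ere mass $\prod_{i\in I}b_i^{-1}$, supported where all $|\ell_i/b_i|\leq2\sigma$.

Consider the open set where $|\ell_i/b_i|<3\sigma$ for $i\in I$ and $\ell_i<0$ for $i\notin I$. On it we have $\ell_i/b_i\leq-10\sigma$ for $i\notin I$. So $(z_i)_{i\in I}$ maps it properly to a product of annuli, with an integer degree $k_I\geq0$ that does not depend on $b$. Therefore
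\[
\int_{K_b}(\ddc U_b)^n=\sum_Ik_I\prod_{i\in I}b_i^{-1}=:\CF(b).
\]
Since $|dz_i|\leq C$, this integral converges to the same integral on $\CC$. The integers $k_I$ are thus bounded, and we may assume that they do not depend on $j$. Now (i) follows from Stokes' theorem. In (ii), $(\ddc u_b)^n$ vanishes on $\CC$ away from the vertex by homogeneity, so the mass is the Lelong number $\vol(b)$.
\end{proof}

\subsection{The lower bound}
In this subsection, $O(\vep)$ for a function refers to its $L^2$ norm on a fixed ball at scale $s$.

\smallskip\noindent{\bf Step 1: Approximate eigenfunctions.}
For $f\in V_d$, the function $f'=\beta_{\bar k}f_k$ is defined along the whole neck. It satisfies $e^{-t}\|\db f'\|_t\leq C\vep(t)\|f\|_t$, and $\|f\|_t\leq Ce^{(d+\kappa)(s-t)}\|f\|_s$ for $t\leq s$. Choose $\gamma<d^+-d-2\kappa$. Iterating Lemma \ref{lem:hol}(iii) from $t=0$ gives
\[
\dist_s(f',V_d)\leq C\vep(s)\|f\|_s .
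\]
By Lemma \ref{lem:pot}, $\xi$ therefore preserves $V_d$ up to an error $O(\vep)$.

Put $\langle f,g\rangle=\int f\bar g\rho$. For holomorphic $f$ and $g$, integration by parts gives
\begin{equation}\label{eq:sym}
\langle\xi f,g\rangle=\tfrac12\int f_k\overline{g_k}\,\rho^2=\langle f,\xi g\rangle .
\end{equation}
The compression of $\xi$ to $V_d$ is thus hermitian. It converges to the operator acting on $R_a$ by $a$. Let $z_1,\dots,z_N$ be orthonormal eigenvectors spanning the orthogonal complement of the constants, with eigenvalues $b_i$. Then the $z_i$ converge to homogeneous generators of degrees $a_i=\lim b_i$, and
\[
\xi z_i=b_iz_i+e_i,\qquad e_i=O(\vep).
\]
We have $|\db e_i|\leq C|\nabla\nabla\phi|$. By \eqref{eq:psi} and an integration by parts, $\partial e_i=O(\vep)$ as well.

\smallskip\noindent{\bf Step 2: The inequality $\CF(b)\geq\Theta-C\vep$.}
Normalize $|\Omega|(x)=1$. For a set $I$ of $n$ indices put
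\[
J_I=\Big(\bigwedge_{i\in I}dz_i\Big)^{\otimes m}\big/\,\Omega,\qquad p_I(b)=m\Big(\sum_{i\in I}b_i-n\Big).
\]
Since $\nabla_\xi\,dz_i=\partial(\xi z_i)-dz_i$ and $|\nabla\Omega|\leq C\vep^2$, we get $\xi J_I=p_I(b)J_I+O(\vep)$. For a monomial, $\xi z^\mu=(b\cdot\mu)z^\mu+O(\vep)$. Fix $I$ such that the limit of $J_I$ is not zero.

Let $\mathfrak a\subset\BR^N$ be the affine subspace of those $b'$ for which
\[
b'\cdot\mu=b'\cdot\mu'\ \text{ if }\langle z^\mu,z^{\mu'}\rangle_\CC\neq0,\qquad b'\cdot\mu=p_I(b')\ \text{ if }\langle J_I,z^\mu\rangle_\CC\neq0 .
\]
It contains $a$, and finitely many of these equations define it. By \eqref{eq:sym}, $b$ satisfies each of them up to $O(\vep)$. Hence $|b-b'|\leq C\vep$ for some $b'\in\mathfrak a$.

The field $\sum b_i'z_i\partial_{z_i}$ is symmetric for the form $\langle\,,\rangle_\CC$ on polynomials. So it preserves the kernel of this form, which is the ideal of $\CC$. It acts on $J_I$ with weight $p_I(b')$, hence on $\Omega$ with weight $mn$. Theorem \ref{thm:DS}(iii) and Lemma \ref{lem:trop}(ii) give $\CF(b')\geq\Theta$, and the claim follows.

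\smallskip\noindent{\bf Step 3: The identity $\CF(b)=\Theta(s)+O(\vep)$.}
Put $u=u_b\circ z$, $v=\log\phi$ and $\mathbf e=|\psi|+\sum|e_i|$. Let $\chi=\chi(\phi)$ be a cut-off function equal to $1$ near $K_b$. On $\operatorname{supp}\chi\setminus K_b$ the forms $du$, $dv$, $\ddc u$ and $\ddc v$ are uniformly bounded. By the homogeneity of $u_b$ and the definition of $\psi$,
\[
|\xi u-1|+|\xi v-1|+|\iota_\xi\ddc u|+|\iota_\xi\ddc v|\leq C\mathbf e .
\]
Let $\mathcal T=\sum_{i=0}^{n-1}(\ddc u)^i\wedge(\ddc v)^{n-1-i}$. The top-degree forms $(\ddc u)^n$ and $\partial\phi\wedge\db(u-v)\wedge\mathcal T$ are pointwise at most $C\mathbf e$. Where $|\xi|^2\geq\frac12$ this follows by contracting with $\bar\xi$, and elsewhere $|\psi|\geq\frac12$. By Stokes' theorem,
\begin{align*}
\CF(b)&=-\int d\chi\wedge d^cu\wedge(\ddc u)^{n-1}+O(\vep)=-\int d\chi\wedge d^cv\wedge(\ddc v)^{n-1}+O(\vep)\\
&=-\frac1n\int\chi'(\phi)\,\phi^{-n}|\xi|^2+O(\vep).
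\end{align*}
The last expression equals $\Theta(s)+O(\vep)$ by \eqref{eq:psi}. Steps 2 and 3 prove the lower bound. \qed

\subsection{The upper bound}
The argument is a finite-scale analogue of the proof that K\"ahler--Einstein metrics give lower bounds for volumes of valuations \cite{Berm16, Liu18}. The rays are built from envelopes as in Ross--Witt Nystr\"om \cite{RWN14}. Put $T'=\lfloor T-s\rfloor-2$.

\smallskip\noindent{\bf Step 1: Coordinates of pure growth.}
We enlarge $d$ so that the following holds: for all $t\in[0,T]$ and $y\in B_t\setminus B_{t+1}$, some $f\in V_d$ with $\|f\|_t=1$ has $|f(y)-f(x)|\geq c$. If no $d$ had this property, a diagonal sequence would give a cone of the neck whose coordinate ring does not separate the vertex from some other point.

For $a\in\Sigma\cap(0,d]$, let $W_a$ be the orthogonal complement of $V_{a^-}$ in $V_a$ for the norm $\|\cdot\|_{s+T'}$. It converges to $R_a$ at scale $s+T'$. By Lemma \ref{lem:hol}(i) and (ii), for each $\kappa>0$ its nonzero elements satisfy $|\nu(f,s+t)-a|\leq\kappa$ for all integers $t\in[-s,T']$. Hence $W_a$ converges to $R_a$ at all scales between $s$ and $s+T'$.

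Let $z_1,\dots,z_N$ be the union of bases of the spaces $W_a$, orthonormal at scale $s$, and let $a=(a_i)$ now denote their degrees. Apply Lemma \ref{lem:trop} and put $u=u_a\circ z$. Its mass is $\CF(a)=\Theta$. By the choice of $d$, we have $u\geq-2(1+O(\kappa))t-C$ on $B_{s+t}\setminus B_{s+t+1}$ for $0\leq t\leq T'$. Set $t_0=c_0T'$, where $c_0>0$ is small and is fixed below. Then
\begin{equation}\label{eq:K}
K:=\{u\leq-2t_0\}\subset B_{s+(1-O(\kappa))t_0-C}.
\end{equation}

\smallskip\noindent{\bf Step 2: A mean value inequality on $K$.}
We claim that at scale $s$
\begin{equation}\label{eq:Kmean}
|g(x)|^2\leq Ce^{2nt_0}\int_K|g|^2\qquad\text{for holomorphic }g .
\end{equation}
We first show that $|J_I|\leq Ce^{-pt_0}$ on $K$ for every $I$, where $p=p_I(a)$. We may assume $p>0$. The gradient estimate gives $\|J_I\|_{s+t}\leq Ce^{-(p-O(\kappa))t}$ for $0\leq t\leq T'$.

Choose monomials in $z$ whose limits form a basis of $R_{\leq p}$. Lemma \ref{lem:hol}(ii) applies to their span, and to the span of those of degree less than $p$. Write
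\[
J_I=P_{<p}+P_p+J',
\]
where $P_{<p}$ and $P_p$ are combinations of these monomials of degree less than $p$ and equal to $p$, and $J'$ is orthogonal to all of them on $B_{s+T'}$. We bound the three terms in turn.

We have $\nu(J',s+T')\geq p^+-\kappa$, and by Lemma \ref{lem:hol}(i) the same holds at the earlier scales. The norm $\|J'\|_s$ is bounded, since otherwise $J'/\|J'\|_s$ would converge to a nonzero element of $R_{\leq p}$. By \eqref{eq:K}, $|J'|\leq Ce^{-pt_0}$ on $K$ if $\kappa$ is small.

The same bound holds for $P_p$, because $|z_i|\leq Ce^{-a_it_0}$ on $K$.

Finally, $J_I$, $J'$ and $P_p$ have norm at most $Ce^{-(p-O(\kappa))T'}$ on $B_{s+T'}$, and hence so does $P_{<p}$. Lemma \ref{lem:hol}(ii) gives $\|P_{<p}\|_s\leq Ce^{-(p-p^--O(\kappa))T'}$. This is at most $Ce^{-pt_0}$ when $c_0$ is small.

Now put $\zeta_i=e^{a_it_0}z_i$. The bounds on the $J_I$ say that $(\ddc|\zeta|^2)^n\leq Ce^{2nt_0}\om^n$ on $K$. The map $\zeta$ is proper from an open subset of $K$ to a ball of fixed radius, and $\zeta(x)\to0$. The Lelong--Jensen formula \cite[III.6]{Dem} gives $|g(x)|^2\leq C\int_K|g|^2(\ddc|\zeta|^2)^n$. This proves \eqref{eq:Kmean}.

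\smallskip\noindent{\bf Step 3: Envelopes.}
Let $U=\{\phi<A\}$, $U_0=\{\phi<\frac14\}$ and $u'=\max(u,-2t_0)$. Choose $C_0>0$ with $u+C_0\geq0$ near $\partial U_0$. For $\tau\in[0,1]$, let $P_\tau$ be the largest psh function on $U$ such that
\[
P_\tau\leq\phi\ \text{ on }U,\qquad P_\tau\leq\tfrac12+\tau(u'+C_0)\ \text{ on }U_0 .
\]
On $\{A/2\leq\phi\leq A\}$ we have $|u-\log A|\leq C_1$, $|\partial u|\leq C_1A^{-1/2}$ and $|\partial\phi|\leq C_1A^{1/2}$, with $C_1$ independent of $A$. Let $\chi$ be a cut-off function equal to $1$ below $\frac12$ and to $0$ above $\frac34$. For a large fixed $A$, the function
\[
\phi+\tau\,\chi(\phi/A)\,(u'-\log A-C_1)
\]
is psh and satisfies both constraints. Hence $P_\tau$ is bounded and equals $\phi$ near $\partial U$, so its total mass is $\Vol U$.

The measure $(\ddc P_\tau)^n$ is carried by the two contact sets. It is at most $\om^n$ on the first and at most $\tau^n(\ddc u')^n$ on the second. Since $u'$ has mass $\Theta$, we obtain
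\begin{equation}\label{eq:noncontact}
\Vol\{P_\tau<\phi\}\leq\Theta\tau^n .
\end{equation}

\smallskip\noindent{\bf Step 4: Convexity.}
Let $\tau$ run through a finite grid in $[0,1]$ that contains $0$ and $1$ and has mesh at most $\vep$. Put
\[
\phi_t=\max_\tau(P_\tau+\tau t),\qquad h=\max\{\tau:P_\tau=\phi\}.
\]
Then $\phi_0=\phi$, and $\phi_t\geq\phi+th$ for $t\geq0$. Let $\mathsf k(t)$ be the logarithm of the Bergman kernel at $x$ of the domain $\{\phi_t<1\}$ with the measure $(1-\phi_t)^2e^{-\vep^2\phi}\om^n$.

The function $\phi_{\re t}$ is psh on $\BC\times U$, and $\Ric\geq-\vep^2\om$. Berndtsson's theorem says that the logarithm of the fibrewise Bergman kernel of a pseudoconvex family with semipositive weight is subharmonic \cite{Ber06, GZ15}. So $\mathsf k$ is convex. For $t_1=2t_0-C_0$ we have $\phi_{t_1}\leq\frac12$ on $K$, and \eqref{eq:Kmean} gives
\begin{equation}\label{eq:kT}
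\mathsf k(t_1)\leq nt_1+C .
\end{equation}

Next we show that
\begin{equation}\label{eq:k0}
\mathsf k(0)=-\log\int\rho^2+O(\vep^2).
\end{equation}
Choose a smooth $\chi_0$ supported in $[\frac14,\frac12]$ with $\int\chi_0\,d(t^n)=\int_0^1(1-t)^2d(t^n)$. The smooth solution of $n\Gamma+t\Gamma'=(1-t)^2-\chi_0$ satisfies $\Gamma(1)=0$ and $|\Gamma'|\leq C(1-t)^2$. Let $g$ be holomorphic with $\int|g|^2\rho^2=1$. Then $\int_{\phi<1}g\dv(\Gamma(\phi)\bar\xi)=0$. By \eqref{eq:psi}, Lemma \ref{lem:pot} and \eqref{eq:mean},
\[
\int g\rho^2=\int g\,\chi_0(\phi)+O(\vep)=\Theta(s)\,g(x)\int\chi_0\,d(t^n)+O(\vep).
\]
So $|g(x)|^2\leq C\vep^2$ if $g$ is orthogonal to the constants. This proves \eqref{eq:k0}.

Using the constant function as a competitor at $t=\vep$, we get
\[
\mathsf k(\vep)\geq-\log\int(\rho-\vep h)_+^2-C\vep^2 .
\]
Together with convexity, \eqref{eq:kT} and \eqref{eq:k0}, this yields
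\begin{equation}\label{eq:slope}
\frac{2\int\rho h}{\int\rho^2}-C\vep\leq\frac{\mathsf k(\vep)-\mathsf k(0)}\vep\leq n+\frac C{T'} .
\end{equation}
On the other hand, \eqref{eq:noncontact} gives for every $\tau\in[0,1]$
\[
\int_{\{h\geq\tau\}}\rho\geq\int\min(\rho,1-\tau)-(1-\tau)\Theta\tau^n-C\vep .
\]
Integrating in $\tau$ and using \eqref{eq:psi}, we find
\[
\int\rho h\geq\frac n2\int\rho^2+\frac{\Theta(s)-\Theta}{(n+1)(n+2)}-C\vep .
\]
Comparison with \eqref{eq:slope} proves the upper bound, and with it Theorem \ref{thm:loj}. \qed

\subsection{Decay along the neck}
From now on $\gamma$ is fixed. Let $\CI_l$ be the set of integers in $[l,T-l]$.

\begin{cor}\label{cor:decay}
For all $l\geq1$ we have $\sum_{s\in\CI_l}\vep(s)^2\leq C/l$.
\end{cor}

\begin{proof}
Put $X(l)=\lambda(T-l)-\lambda(l)$, and let $l_0\leq l\leq T/8$. By averaging, some $l'\in[2l,3l]$ satisfies
\[
\vep(l')^2+\vep(T-l')^2\leq CX(l)/l+Ce^{-\gamma l}.
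\]
Theorem \ref{thm:loj} gives $X(4l)\leq X(l')\leq C\sqrt{X(l)/l}+C/l$. The quantity $Y(l)=lX(l)$ thus satisfies $Y(4l)\leq C\sqrt{Y(l)}+C$, so it is bounded. The sum in question is at most $CX(l/2)+Ce^{-\gamma l/2}$.
\end{proof}

\section{The complex Hessian estimate}\label{sec4}

In \S\S4.1--4.3 we assume $l_0\leq s\leq T-l_0$, with $l_0$ a large constant. At scale $s$ we put
\[
Lw=\bar\xi w-w,\qquad D(w)=\int\rho^2|Lw|^2 .
\]

\subsection{A sharp $\db$-estimate}

\begin{lem}\label{lem:sharp}
There is $d\in\Sigma$ with $d\geq d_0$ and the following property. At scale $s$, let $w$ be real and harmonic on $\{\beta<2\}$ with $\|w\|_{C^1}\leq1$. Assume that $\int w\bar g\,(1-\beta)_+\,q=0$ for all $g\in V_d$. Then
\[
\int\rho^2|\partial w|^2-2\int\rho w^2\geq cD(w)-C\vep^2 .
\]
\end{lem}

\begin{proof}
\noindent{\bf Step 1: H\"ormander's estimate.}
Fix $t>0$ and work on the Stein domain $\{\rho>t\}$. Let $g$ be the projection of $w$ to the holomorphic functions in $L^2(\rho^2)$, and let $v=w-g$. Then $v/\rho$ is orthogonal to the holomorphic functions in $L^2(\rho^3)$. The weight $-3\log\rho$ has curvature $3\rho^{-1}\om_*$, where $\om_*=\om+\rho^{-1}d\phi\wedge d^c\phi$. Since $|\Ric|\leq\vep^2$, H\"ormander's estimate gives
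\[
(3-C\vep^2)\int\rho|v|^2\leq\int\rho^4\,|\db(v/\rho)|^2_{\om_*}.
\]
For a $(0,1)$-form $\zeta$ one has $|\zeta|_{\om_*}^2=\min_{a\in\BC}\big(|\zeta-a\db\phi|^2+\rho|a|^2\big)$. Taking $a=(v+\rho a')/\rho^2$ bounds the last integrand by
\[
\rho^2|\db w|^2+\rho|v|^2-2\rho^2\re(\overline{a'}\,Lv)+\rho^2|a'|^2(\rho+|\xi|^2).
\]
Choose $a'=c_1Lv$, with a constant $c_1>0$ such that $c_1(\rho+|\xi|^2)\leq1$. As $Lv=Lw+g$, we obtain
\[
(2-C\vep^2)\int\rho|w-g|^2+c_1\int\rho^2|Lw+g|^2\leq\int\rho^2|\partial w|^2 .
\]
Let $t\to0$ and take a weak limit. The same inequality then holds on $\{\rho>0\}$ for some holomorphic $g$. Expanding the squares and writing $\|g\|^2=\int\rho|g|^2$, we find
\begin{equation}\label{eq:horm}
\int\rho^2|\partial w|^2-2\int\rho w^2\geq\frac{c_1}2D(w)+\|g\|^2-4\Big|\int\rho w\bar g\Big|-C\vep^2 .
\end{equation}

\noindent{\bf Step 2: Almost orthogonality.}
Fix $\kappa>0$ with $32\kappa^2\leq c_1$. By \eqref{eq:horm} it suffices to prove that, for $d$ large and all holomorphic $g$,
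\begin{equation}\label{eq:orth}
\Big|\int\rho w\bar g\Big|\leq\big(\kappa\sqrt{D(w)}+C\vep\big)\|g\| .
\end{equation}
Decompose $g$ along $V_d$ and its orthogonal complement in $L^2(\rho)$. The first component contributes at most $C\vep\|g\|$, by the hypothesis and Lemma \ref{lem:pot}. So assume $g\perp V_d$.

The integrals of $\dv(\bar g\rho^3\nabla^{1,0}w)$ and $\dv(\bar gw\rho^2\xi)$ vanish. The first identity reads $\int\bar g\rho^2\,\bar\xi w=0$. Combining it with the second and using $|\xi|^2=1-\rho+\psi$, we get
\[
2\int\rho w\bar g=\int\bar g\rho^2\big(\overline{Lw}-(n+3)Lw\big)-2\int\bar gw\rho\,\psi .
\]
The last term is at most $C\vep\|g\|$. The first is at most $(n+4)\sqrt{D(w)}\,(\int\rho^2|g|^2)^{1/2}$.

On a cone, a homogeneous $g$ of degree $a$ has $\int\rho^2|g|^2=\frac2{a+n+2}\|g\|^2$. Along a sequence with $\|g\|=1$, the integral $\int\rho^2|g|^2$ passes to the limit, because the extra factor $\rho$ is small near the boundary. The limit function is orthogonal to $R_{\leq d}$. Hence $\int\rho^2|g|^2\leq\frac3d\|g\|^2$ for $j$ and $l_0$ large. This proves \eqref{eq:orth} for large $d$.
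\end{proof}

\subsection{Almost monotonicity}
With this $d$, define in the original metric of the neck
\[
Q_s(w)=\min_{h\in V_d}\ e^{(2n+4)s}\int(w-\re h)^2\,(1-e^{2s}\beta)_+\,q .
\]
For the minimizing $h$ we write $w^{(s)}=e^{2s}(w-\re h)$, viewed as a function at scale $s$. Note that $\sqrt{Q_s}$ is a seminorm and that $Q_s(w)\leq C[w]_s^2$.

\begin{prop}\label{prop:mono}
If $w$ is real and harmonic on $B_{s-3}$, then
\[
Q_{s+1}(w)+c\int_s^{s+1}D(w^{(t)})\,dt\leq Q_s(w)+C\alpha(s)\,Q_{s-3}(w).
\]
\end{prop}

\begin{proof}
Let $t\in[s,s+1]$ and work at scale $t$. By Lemma \ref{lem:hol}(ii), the norms of $\re V_d$ on fixed balls are uniformly equivalent. So $\|w^{(t)}\|^2_{C^1(\beta<2)}\leq CQ_{s-3}(w)$.

We may differentiate $Q_t$ with the minimizer held fixed. We use $\dv(\chi(\beta)\nabla^{1,0}\beta)=(n\chi+\beta\chi')q$ and integrate by parts twice. This gives
\[
\frac{d}{dt}Q_t(w)=-\frac2{\Theta(t)}\Big(\int(1-\beta)_+^2\,|\partial w^{(t)}|^2-2\int(1-\beta)_+\,q\,(w^{(t)})^2\Big).
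\]
By Lemmas \ref{lem:green} and \ref{lem:pot}, replacing $\beta$ by $\phi$ and $q$ by $1$ costs at most $C\alpha(s)Q_{s-3}(w)$. The minimizer satisfies the orthogonality hypothesis of Lemma \ref{lem:sharp}, and $\vep^2\leq C\alpha$. Integrating in $t$ gives the result.
\end{proof}

\subsection{Summability of the error}

\begin{prop}\label{prop:sum}
We have $\sum_{s\in\mathbb Z\cap[0,T]}\alpha(s)\leq C$.
\end{prop}

\begin{proof}
The idea is to apply Proposition \ref{prop:mono} to $\eta_s$ itself, which is almost harmonic.

\smallskip\noindent{\bf Step 1: Dissipation.}
Fix an integer $s$, and let $v$ be the harmonic function on $B_{s-4}$ with the boundary values of $\eta_s$. Since $\Delta\eta_s=n(q-\lambda(s))$, the function $e^{2s}(v-\eta_s)$ is $O(\vep^{1+\theta})$ in $W^{2,2}(B_{s-3})$ at scale $s$. In particular $Q_{s-3}(v)\leq C\vep^2$. Put
\[
y(s)=Q_s(\eta_s)\leq C\vep(s)^2,\qquad D_s=\int_s^{s+1}D(v^{(t)})\,dt .
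\]
Proposition \ref{prop:mono} and \eqref{eq:etashift} give
\begin{equation}\label{eq:diss}
y(s+1)+cD_s\leq y(s)+C\vep(s)^{2+\theta}.
\end{equation}

\noindent{\bf Step 2: Dissipation controls $E$.}
Choose $t\in[s,s+1]$ with $D(v^{(t)})\leq D_s$. Work at scale $t$ and write $v$ for $v^{(t)}$. Then $\|v\|_{C^1}\leq C\vep$ and $\|\ddc v-E\|_{L^2}\leq C\vep^{1+\theta}$. Since $v$ is harmonic, integration by parts gives
\[
\int\rho^3\big(|\nabla\nabla v|^2+\Ric(\partial v,\db v)\big)=\int(\rho^3)_{k\bar l}\,v_{\bar k}v_l=\int\big(6\rho|\xi v|^2-3\rho^2|\partial v|^2\big)=6\int\rho\,(\xi v)\,Lv .
\]
Hence $\int\rho^3|\nabla\nabla v|^2\leq C\vep\sqrt{D_s}+C\vep^4$.

Let $\Gamma=\Gamma(\beta)\geq0$ equal $1$ on $\{\beta\leq e^{-2}\}$ and vanish on $\{\beta\geq\frac12\}$. From $\Delta\beta=nq$ and $|\partial\beta|^2=q\beta$ we get
\[
\int\Gamma\big(\beta_{k\bar l}v_{l\bar k}+\beta_{kl}v_{\bar k\bar l}\big)=-\int v_{\bar k}\big(2n\Gamma q_k+\Gamma'(q\beta)_k\big)+O(\vep^3).
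\]
The integral on the right is linear in $q$. It vanishes for $q\equiv1$, because $v$ is harmonic. One more integration by parts therefore bounds it by $C\|q-1\|_{L^2}\|\partial v\|_{L^2}\leq C\vep^{2+\theta}$. On the left, $\beta_{k\bar l}v_{l\bar k}=\langle E,\ddc v\rangle$. We conclude that
\begin{equation}\label{eq:E}
\|E\|_{s+2}^2\leq C\int\Gamma\,|S|\,|\nabla\nabla v|+C\vep^{2+\theta}\leq C\vep^{3/2}D_s^{1/4}+C\vep^{2+\theta}.
\end{equation}

\noindent{\bf Step 3: Summation.}
Let $l\geq l_0$ with $\CI_{2l}\neq\emptyset$. By Corollary \ref{cor:decay}, $\sum_{\CI_l}\vep^{2+\theta}\leq Cl^{-1-\theta/2}$, and some integer $s_0\in[l,2l]$ has $y(s_0)\leq Cl^{-2}$. Summing \eqref{eq:diss} from $s_0$ gives $\sum_{\CI_{2l}}D_s\leq Cl^{-1-\theta/2}$. By \eqref{eq:E} and H\"older's inequality,
\[
\sum_{s\in\CI_{2l}}\big(\|E\|_{s+2}^2+\vep(s)^{2+2\theta}\big)\leq Cl^{-1-\theta/8}.
\]
The set $\CI_{2l}\setminus\CI_{4l}$ has $O(l)$ elements. By Cauchy--Schwarz, the sum of $\|E\|_{s+2}+\vep(s)^{1+\theta}$ over it is at most $Cl^{-\theta/16}$. We sum over dyadic $l$. Only boundedly many integers near the two ends remain, and the proposition follows from the definition of $\alpha$.
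\end{proof}

\subsection{Proof of Theorem \ref{thmC}}\label{sec:proofC}
We may take $w$ real. Assume first that $\Delta w$ is constant, and set
\[
\CN(r)=|\Delta w|+r^{-2}\inf_h\sup_{B(x,r)}|w-h|,
\]
where $h$ runs over the pluriharmonic functions on $B(x,r)$. Clearly $\CN(r')\leq(r/r')^2\CN(r)$ for $r'<r$. Averaging over small holomorphic circles about $x$ gives $|\ddc w|(x)\leq C_n\liminf_{r\to0}\CN(r)$. So it suffices to prove $\CN(r)\leq C\CN(1)$.

We claim that there are $\vartheta,C>0$, depending only on $n,m,v_0$, with the following property. If $r'<r<\vartheta$ and the volume ratio at $x$ oscillates by at most $\vartheta$ on $[\vartheta r',r/\vartheta]$, then $\CN(r')\leq C\CN(r)$.

Otherwise there are examples with $\vartheta_j\to0$ and $\CN(r_j')/\CN(r_j)\to\infty$. Rescale $r_j/\sqrt{\vartheta_j}$ to $1$ and put $e^{-T_j}=\vartheta_jr_j'/r_j$. This is a neck, and the scales of $r_j$ and $r_j'$ are at a distance tending to infinity from both ends.

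Take $h$ nearly optimal at radius $r_j$. The function $w'=w-h-\frac{\Delta w}n\phi^0$ is harmonic, and $Q_s(\phi^0)\leq C$ for all $s$ by Lemma \ref{lem:pot}. So $Q_s(w')\leq C\CN(r_j)^2$ for the first four integers $s$ with $B_s\subset B(x,r_j)$. By Proposition \ref{prop:mono}, the running maximum of $Q_s(w')$ grows at each later step by a factor at most $1+C\alpha(s)$. The product of these factors is bounded by Proposition \ref{prop:sum}. The mean value inequality now gives $\CN(r_j')\leq C\CN(r_j)$. This contradiction proves the claim.

By Bishop--Gromov, the volume ratio has bounded total variation on $(0,1]$. So $(0,1]$ is the union of at most $C/\vartheta$ intervals on which it oscillates by at most $\vartheta$. We apply the claim inside each interval and the trivial inequality near its ends. This gives $\CN(r)\leq C\CN(1)$.

The general case follows by Wang's argument \cite{Wan06}. Normalize the sum of the two norms of $w$ to be $1$. Let $w_i$ solve $\Delta w_i=\Delta w(x)$ on $B(x,2^{-i})$ with the boundary values of $w$, starting from a fixed $i$ for which this ball is much smaller than $M$. Then $|w_i-w|\leq C2^{-i(2+\delta)}$. Rescaled balls are again admissible, so $|\ddc(w_{i+1}-w_i)|(x)\leq C2^{-i\delta}$. Classical Schauder theory on the fixed manifold gives $\ddc w_i(x)\to\ddc w(x)$, and we sum over $i$. \qed

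\section{Smoothable case}\label{sec5}

We return to the setting of Theorem \ref{thmA}. Cover $X_0$ by finitely many Stein open sets $U_i\subset\CX$ such that, near $\overline{U_i}$, the form $\om$ has a smooth potential and $mK_{\CX/\BD}$ has a generator $\Omega_i$. A smooth metric on $mK_{\CX/\BD}$ defines adapted measures $\mu_t$. Write
\[
\homg_t=\om_t+\ddc\varphi,\qquad\homg_t^n=e^F\mu_t,\qquad u=1+\tr_{\homg_t}\om_t .
\]
In this section norms, Laplacians and integrals refer to $\homg_t$. Constants are uniform for small $t\neq0$. We use two known facts.
\begin{itemize}
\item By \cite[Thm.~5.3 and Prop.~5.6]{PTT23}, for every $p<\infty$,
\begin{equation}\label{eq:PTT}
\|\varphi\|_{L^\infty}+\|F\|_{L^\infty}+\|u\|_{L^p}\leq C_p .
\end{equation}
\item The densities $\mu_t/\om_t^n$ are bounded in $L^{p_0}(\om_t^n)$ for some $p_0>1$. An $\om_t$-psh solution of a Monge--Amp\`ere equation with density bounded in some $L^p(\om_t^n)$, $p>1$, has uniformly bounded oscillation. See \cite{DGG23} and \cite[\S2.1]{PTT23}.
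\end{itemize}

\subsection{Gradient and Laplacian estimates}
We begin with a barrier built from an auxiliary Monge--Amp\`ere equation, in the manner of \cite{GPT23}.

\begin{lem}\label{lem:barrier}
For every smooth $f\geq0$ on $X_t$ there is a smooth $\Psi$ with $|\Psi|\leq C\|f\|_{L^{2n}}$ and $\Delta\Psi\geq f-C\|f\|_{L^{2n}}$.
\end{lem}

\begin{proof}
Assume $\|f\|_{L^{2n}}=1$ and solve $(\om_t+\ddc v)^n=c_f(1+f)^n\homg_t^n$. The constant $c_f$ is bounded above and below. By H\"older's inequality the density is bounded in some $L^p(\om_t^n)$ with $p>1$, so we can take $|v|\leq C$. The arithmetic-geometric mean inequality gives $\Delta(v-\varphi)\geq nc_f^{1/n}f-n$. A multiple of $v-\varphi$ has the required properties.
\end{proof}

\begin{prop}\label{prop:grad}
We have $u+|\partial F|^2\leq C$. Moreover there is a function $P$ with $0\leq P\leq C$ and $\Delta P\geq c|\Ric|^2-C$.
\end{prop}

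\begin{proof}
On $U_i\cap X_t$, the Ricci potential $H=-\frac1m\log|\Omega_i|^2$ differs from $F$ by a smooth function on $U_i$ and a bounded constant. It satisfies $\Ric=-\ddc H$ and $\Delta H=-\bar s_t$, where the scalar curvature $\bar s_t$ is bounded. Following Chen--Cheng \cite{ChCh21}, put $Y_i=e^{H/2}|\partial H|^2$ and $A_{kl}=H_{kl}+\frac12H_kH_l$. Bochner's formula gives
\[
\Delta Y_i=e^{H/2}\big(|\Ric|^2+|A|^2\big)-\tfrac12\bar s_tY_i,\qquad|\partial Y_i|\leq e^{H/2}|\partial H|\big(|\Ric|+|A|\big).
\]
Take smooth functions $\chi_i$ compactly supported in $U_i$, with $\sum\chi_i^2\geq1$ near $X_0$. Every such function on $\CX$ satisfies $|\partial\chi|^2+|\ddc\chi|\leq Cu$ on $X_t$. The bisectional curvature of $\om_t$ is bounded above, so the Chern--Lu inequality gives $\Delta u\geq-|\Ric|u-Cu^2$. It follows that $P=u+\sum\chi_i^2Y_i$ is comparable to $u+|\partial F|^2$, and that
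\begin{equation}\label{eq:P}
\Delta P\geq c|\Ric|^2-CuP .
\end{equation}
We also have $|\Delta F|\leq Cu$. Hence $\int|\partial F|^2\leq C$, and so $\int P\leq C$.

Let $\Psi$ be the barrier for $f=CuP$. Note that $\Delta F^2\geq2|\partial F|^2-Cu$ and $-\Delta\varphi=u-n-1$. For suitable constants $C_1$ and $C_2$ we get
\[
\Delta\big(P+\Psi+C_1F^2-C_2\varphi\big)\geq P-C(1+\|uP\|_{L^{2n}}).
\]
The maximum principle and \eqref{eq:PTT} give
\[
\sup P\leq C+C\|u\|_{L^{4n}}\|P\|_{L^{4n}}\leq C+C(\sup P)^{1-\frac1{4n}}.
\]
Thus $P\leq C$, and \eqref{eq:P} gives the last assertion.
\end{proof}

\subsection{Non-collapsing}
Proposition \ref{prop:grad} gives a Kato-type bound on the Ricci curvature. Such bounds are known to control volume ratios; see \cite{CMT24}. We give a direct proof of the statement we need.

\begin{prop}\label{prop:nc}
If $\Lambda\geq\max(2,\sup|\Ric|)$, then $\Vol B(x,\Lambda^{-1/2})\geq c\Lambda^{-n}$ for all $x\in X_t$.
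\end{prop}

\begin{proof}
By Lemma \ref{lem:barrier} and the maximum principle, $(1-\Delta)^{-1}:L^{2n}\to L^\infty$ is uniformly bounded. By duality and interpolation, so is $(1-\Delta)^{-n}:L^2\to L^\infty$. The heat kernel is therefore uniformly bounded at times $\tau\geq\frac12$.

In the rest of this proof we use the Riemannian normalizations. Write the heat kernel measure based at $x$ as $d\nu=(4\pi\tau)^{-n}e^{-f}dV$, and put
\[
\mathsf N(\tau)=\int f\,d\nu-n,\qquad\mathsf W=(\tau\mathsf N)',\qquad\mathsf R(\tau)=\|\Ric\|_{L^2(\nu)}.
\]
Differentiating $\int P\,d\nu$ in $\tau$ gives $\int_0^1\mathsf R^2d\tau\leq C$. Ni's formula \cite{Ni04} reads
\[
\mathsf W'=-2\tau\int\Big(\big|\nabla^2f-\frac g{2\tau}\big|^2+\Ric(\nabla f,\nabla f)\Big)d\nu .
\]
Integration by parts shows $\int|\nabla f|^4d\nu\leq C\int|\nabla^2f|^2d\nu$. Hence $\mathsf W'\leq C(\tau\mathsf R^2+\mathsf R)$, and $\mathsf W(\tau)\geq\mathsf W(\tau')-C$ for $\tau<\tau'\leq1$.

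On $[\frac12,1]$, the function $\mathsf N$ is bounded below by the kernel bound and above by Jensen's inequality. So $\mathsf W(\tau')\geq-C$ for some $\tau'\in[\frac12,1]$. It follows that $\mathsf W\geq-C$, and then $\mathsf N\geq-C$, on $(0,\frac12]$. At $\tau=1/\Lambda$ the Li--Yau bounds \cite{LY86} give $\mathsf N(\tau)\leq\log\big(\tau^{-n}\Vol B(x,\sqrt\tau)\big)+C_n$. This finishes the proof.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thmA}]
Proposition \ref{prop:grad} gives $\homg_t\geq C^{-1}\om_t$, and $|\partial H|\leq C$ on each $U_i\cap X_t$. In particular, every ball of a small fixed radius is relatively compact in some $U_i\cap X_t$.

Let $\Lambda=\max|\Ric(\homg_t)|$ be attained at $x$, and suppose that $\Lambda$ is large. The metric $\Lambda\homg_t$ has a potential on the Stein manifold $U_i\cap X_t$. By Proposition \ref{prop:nc}, $(U_i\cap X_t,\Lambda\homg_t,x)$ is admissible for a suitable $i$, with uniform constants. In this metric $|\ddc H|(x)=1$, $|\partial H|\leq C\Lambda^{-1/2}$ and $\Delta H=-\bar s_t/\Lambda$. Theorem \ref{thmC} applied to $H-H(x)$ gives
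\[
1\leq C\Lambda^{-1/2}+C\Lambda^{-1}.
\]
Hence $\Lambda\leq C$. Proposition \ref{prop:nc} now bounds the volume of all unit balls from below. Since the total volume is bounded, so is the diameter.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
The Ricci bound passes to the smooth limit on $X_0^\reg$. The rest follows the K\"ahler--Einstein case \cite{RZ11, DS14}.

Let $Z$ be the Gromov--Hausdorff limit of a subsequence of $(X_{t_k},\homg_{t_k})$. It is a non-collapsed Ricci limit space, and so an $\mathrm{RCD}(-C,2n)$ space. The bound $\om_t\leq C\homg_t$ yields a Lipschitz map $p:Z\to X_0$. Smooth convergence embeds $X_0^\reg$ in $Z$ as an open subset, locally isometrically, and $p$ is the identity there. By volume convergence this subset has full measure, so it is dense.

Suppose that two distinct points of $Z$ have the same image $y\in U_i$. We use Gaussian peak sections on $U_i\cap X_{t_k}$ as in \cite[Prop.~2.2]{DS17}. Since the potentials of $\homg_t$ are uniformly bounded there, we obtain holomorphic functions that are uniformly Lipschitz near $y$ and whose limit separates the two points. On $X_0^\reg$ the limit is bounded and holomorphic. By normality it extends continuously to $y$. As $X_0^\reg$ is dense in $Z$, this is a contradiction.

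So $p$ is a homeomorphism. It is holomorphic on the regular set of $Z$, which is a complex manifold. By normality that set equals $X_0^\reg$. Its complement has codimension at least four \cite{CCT02}. By \cite[II, Thm.~3.7]{CC}, $Z$ is the metric completion of $(X_0^\reg,\homg_0)$. In particular $Z$ does not depend on the subsequence.
\end{proof}

\subsection{Remarks on examples and hypotheses}
Let $\CX\to\BD$ be a $\mathbb Q$-Gorenstein smoothing of a K-stable Fano variety, and let $\mathcal L$ be a line bundle on $\CX$. For small $\delta$, the class of $-K_{\CX/\BD}+\delta\mathcal L$ contains a K\"ahler form near $X_0$. Its Mabuchi functional on $X_0$ is coercive by \cite[Thm.~B]{PTT23}, so Theorems \ref{thmA} and \ref{thmB} apply. For $\delta\neq0$ the metrics are not Einstein, unless $\mathcal L$ is numerically proportional to the canonical class.

Coercivity enters the proof of Theorem \ref{thmA} only through \eqref{eq:PTT}. By \cite[Thm.~5.4]{PTT23}, these bounds need only a bound on the entropy. The estimates of Theorem \ref{thmA} therefore hold for any collection of cscK metrics in the classes $[\om_t]$ with uniformly bounded entropy.

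Two restrictions remain. The blow-up argument needs smooth approximating metrics, so we do not treat klt varieties without a smoothing. We also use local potentials for $\om_t$ near the singularities, which is why $\om$ is assumed K\"ahler on $\CX$ and not only on the fibres.

\begin{thebibliography}{ChCh21}
\small
\bibitem[BT82]{BT82} E. Bedford, B. A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. 149 (1982).
\bibitem[Berm16]{Berm16} R. Berman, \emph{K-polystability of $\mathbb Q$-Fano varieties admitting K\"ahler--Einstein metrics}, Invent. Math. 203 (2016).
\bibitem[Ber06]{Ber06} B. Berndtsson, \emph{Subharmonicity properties of the Bergman kernel and some other functions associated to pseudoconvex domains}, Ann. Inst. Fourier 56 (2006).
\bibitem[BJ25]{BJ25} S. Boucksom, M. Jonsson, \emph{On the Yau--Tian--Donaldson conjecture for weighted cscK metrics}, preprint (2025).
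\bibitem[CMT24]{CMT24} G. Carron, I. Mondello, D. Tewodrose, \emph{Limits of manifolds with a Kato bound on the Ricci curvature}, Geom. Topol. 28 (2024).
\bibitem[CC]{CC} J. Cheeger, T. Colding, \emph{On the structure of spaces with Ricci curvature bounded below I--III}, J. Differential Geom. 46 (1997) and 54 (2000).
\bibitem[CCT02]{CCT02} J. Cheeger, T. Colding, G. Tian, \emph{On the singularities of spaces with bounded Ricci curvature}, Geom. Funct. Anal. 12 (2002).
\bibitem[ChCh21]{ChCh21} X. Chen, J. Cheng, \emph{On the constant scalar curvature K\"ahler metrics I, II}, J. Amer. Math. Soc. 34 (2021).
\bibitem[Chi24]{Chi24} S.-K. Chiu, \emph{Subquadratic harmonic functions on Calabi--Yau manifolds with maximal volume growth}, Comm. Pure Appl. Math. 77 (2024).
\bibitem[Col12]{Col12} T. Colding, \emph{New monotonicity formulas for Ricci curvature and applications I}, Acta Math. 209 (2012).
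\bibitem[CM14]{CM14} T. Colding, W. Minicozzi, \emph{On uniqueness of tangent cones for Einstein manifolds}, Invent. Math. 196 (2014).
\bibitem[CH13]{CH13} R. Conlon, H.-J. Hein, \emph{Asymptotically conical Calabi--Yau manifolds I}, Duke Math. J. 162 (2013).
\bibitem[DZ25]{DZ25} T. Darvas, K. Zhang, \emph{A YTD correspondence for constant scalar curvature metrics}, preprint (2025).
\bibitem[Dem]{Dem} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book (2012).
\bibitem[DGG23]{DGG23} E. Di Nezza, V. Guedj, H. Guenancia, \emph{Families of singular K\"ahler--Einstein metrics}, J. Eur. Math. Soc. 25 (2023).
\bibitem[Don15]{Don15} S. Donaldson, \emph{Algebraic families of constant scalar curvature K\"ahler metrics}, Surv. Differ. Geom. 19 (2015).
\bibitem[DS14]{DS14} S. Donaldson, S. Sun, \emph{Gromov--Hausdorff limits of K\"ahler manifolds and algebraic geometry}, Acta Math. 213 (2014).
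\bibitem[DS17]{DS17} S. Donaldson, S. Sun, \emph{Gromov--Hausdorff limits of K\"ahler manifolds and algebraic geometry II}, J. Differential Geom. 107 (2017).
\bibitem[GZ15]{GZ15} Q. Guan, X. Zhou, \emph{A solution of an $L^2$ extension problem with an optimal estimate and applications}, Ann. of Math. 181 (2015).
\bibitem[GPT23]{GPT23} B. Guo, D. H. Phong, F. Tong, \emph{On $L^\infty$ estimates for complex Monge--Amp\`ere equations}, Ann. of Math. 198 (2023).
\bibitem[GSS26]{GSS26} B. Guo, J. Song, J. Sturm, \emph{Ricci entropy, RCD structures and K\"ahler spaces}, arXiv:2609.28986.
\bibitem[HS17]{HS17} H.-J. Hein, S. Sun, \emph{Calabi--Yau manifolds with isolated conical singularities}, Publ. Math. IH\'ES 126 (2017).
\bibitem[LY86]{LY86} P. Li, S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986).
\bibitem[LS21]{LS21} G. Liu, G. Sz\'ekelyhidi, \emph{Gromov--Hausdorff limits of K\"ahler manifolds with Ricci curvature bounded below II}, Comm. Pure Appl. Math. 74 (2021); arXiv:1903.04390.
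\bibitem[LS22]{LS22} G. Liu, G. Sz\'ekelyhidi, \emph{Gromov--Hausdorff limits of K\"ahler manifolds with Ricci curvature bounded below}, Geom. Funct. Anal. 32 (2022).
\bibitem[Liu26]{Liu26} Yaxiong Liu, \emph{Existence of singular cscK metrics on klt varieties}, arXiv:2611.40313.
\bibitem[Liu18]{Liu18} Yuchen Liu, \emph{The volume of singular K\"ahler--Einstein Fano varieties}, Compos. Math. 154 (2018).
\bibitem[MSY08]{MSY08} D. Martelli, J. Sparks, S.-T. Yau, \emph{Sasaki--Einstein manifolds and volume minimisation}, Comm. Math. Phys. 280 (2008).
\bibitem[Ni04]{Ni04} L. Ni, \emph{The entropy formula for linear heat equation}, J. Geom. Anal. 14 (2004).
\bibitem[PT24]{PT24} C.-M. Pan, T. D. T\^o, \emph{Weighted cscK metrics on K\"ahler varieties}, preprint (2024).
\bibitem[PTT23]{PTT23} C.-M. Pan, T. D. T\^o, A. Trusiani, \emph{Singular cscK metrics on smoothable varieties}, arXiv preprint (2023).
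\bibitem[RZ11]{RZ11} X. Rong, Y. Zhang, \emph{Continuity of extremal transitions and flops for Calabi--Yau manifolds}, J. Differential Geom. 89 (2011).
\bibitem[RWN14]{RWN14} J. Ross, D. Witt Nystr\"om, \emph{Analytic test configurations and geodesic rays}, J. Symplectic Geom. 12 (2014).
\bibitem[Sze24]{Sze24} G. Sz\'ekelyhidi, \emph{Singular K\"ahler--Einstein metrics and RCD spaces}, preprint (2024).
\bibitem[Tru26]{Tru26} A. Trusiani, \emph{A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations}, arXiv:2605.30063.
\bibitem[Wan06]{Wan06} X.-J. Wang, \emph{Schauder estimates for elliptic and parabolic equations}, Chinese Ann. Math. Ser. B 27 (2006).
\bibitem[ZZ26]{ZZ26} J. Zhang, K. Zhou, \emph{On the geometry of non-collapsed polarized cscK surfaces}, arXiv:2606.02816.
\end{thebibliography}

\end{document}
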